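\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\title{Periodic optimal sensor schedules\\ for almost every Kalman filter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Kalman filter may consult one of finitely many sensors at each time, and one looks for the schedule minimizing the long-run average estimation error. Periodic schedules are known to approach the optimal cost. We show that they attain it for an open set of linear systems of full Lebesgue measure. The optimal periodic schedule is unique and locally constant. The dimensions and the number of sensors are arbitrary, and the dynamics may be unstable. This establishes the Hunt--Ott conjecture for the finite-dimensional family of switched Riccati recursions. The proof obtains two incompatible estimates on the periods of the Rauzy graphs of an aperiodic optimal schedule.
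\end{abstract}

\section{Introduction and main results}

A \emph{system with $m$ sensors} is a tuple $\xi=(A,Q,H_1,\dots,H_m)$ of real matrices, where $A$ is $n\times n$, $Q$ is $n\times n$ positive definite, and each $H_a$ is $p\times n$. The state obeys $X_{t+1}=AX_t+w_t$. At time $t$ one sensor $a_t$ is chosen and returns $H_{a_t}X_t+v_t$. The noises are independent centered Gaussian vectors, of covariance $Q$ for $w_t$ and $I$ for $v_t$. Any other measurement covariance can be absorbed in $H_a$.

\begin{definition}
Let $W$ be a positive definite weight and $\kappa_1,\dots,\kappa_m\in\mathbb R$ the prices of the sensors.
\begin{enumerate}
\item The \emph{Riccati map} of the sensor $a$ is
\[
\rho_a(P)=\big((APA^T+Q)^{-1}+H_a^TH_a\big)^{-1}.
\]
Under a \emph{schedule} $(a_t)_{t\ge1}$, the error covariance of the filter satisfies $P_t=\rho_{a_t}(P_{t-1})$.
\item A schedule is \emph{optimal} if it minimizes
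\begin{equation}\label{cost}
\limsup_{N\to\infty}\frac1N\sum_{t=1}^N\big(\tr(WP_t)+\kappa_{a_t}\big).
\end{equation}
\item The pair $(\xi,W)$ is \emph{locked} if there are a periodic schedule $a^*$ and a neighborhood of $(\xi,W)$ on which, for every $P_0\ge0$, the schedule $a^*$ is optimal and every optimal schedule has the same word frequencies as $a^*$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $n,p\ge1$ and $m\ge2$. For every weight $W$ and all prices, the systems $\xi$ such that $(\xi,W)$ is locked form an open set of full Lebesgue measure.
\end{theorem}

\begin{corollary}\label{cor}
The same holds if $P_t$ is replaced in \eqref{cost} by the prediction covariance $AP_tA^T+Q$. In both cases the optimal cost is a real analytic function of $\xi$ on an open set of full measure.
\end{corollary}

Zhao, Zhang, Hu, Abate and Tomlin \cite{ZZ}, and Mo, Garone and Sinopoli \cite{MGS}, proved that periodic schedules approximate the optimal cost. Their results leave open whether a periodic schedule attains it. This is known in models where a transmission resets the covariance, see \cite{HWZS}. For $n=1$ and two sensors, Dance and Silander \cite{DS} showed that optimal policies are of threshold type and generate mechanical words. These include the aperiodic Sturmian words, so one should not expect periodicity for every system. Their analysis rests on the order of the real line.

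In ergodic optimization, Hunt and Ott \cite{HO} conjectured that optimal orbits are periodic for almost every parameter of a typical family. Bousch \cite{Bou} proved this for $\cos2\pi(x-t)$ over the doubling map. Contreras \cite{Con} proved topological genericity among Lipschitz functions. Prevalence was obtained by Gao, Shen and Zhang \cite{GSZ} for smooth functions over analytic expanding circle maps, and by Hao, Koval and Li \cite{HKL} for Lipschitz functions over subshifts of finite type. These last three works draw their perturbations from an infinite-dimensional space. Here only the finitely many entries of $\xi$ may be changed.

The argument runs as follows. In Section~\ref{s2} a Lipschitz subaction gives an exchange inequality for almost optimal schedules. In Section~\ref{s3} we show that the Aubry set almost surely has zero entropy. This confines it to a subshift of finite type of small entropy, a reduction also used in \cite{HKL}; see \cite{Mor} for generic zero entropy. In Section~\ref{s4} we improve the complexity bound to a polynomial one, using a doubling argument of the kind introduced by Gusfield \cite{Gus} for parametric shortest paths. In Section~\ref{s5} a Hankel determinant shows that the Rauzy graphs of an aperiodic optimal schedule have polynomially growing periods. Section~\ref{s6} shows that such growth is impossible and proves Theorem~\ref{main}. The facts specific to the Riccati recursion are collected in Appendix~\ref{app}.

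\section{Lipschitz subactions and the exchange inequality}\label{s2}

The sensors are the letters of our alphabet. A two-sided sequence $z$ has a \emph{past} $z^-=\cdots z_{-1}z_0$ and a \emph{future} $z^+=z_1z_2\cdots$. The shift is $\sigma$. For a subshift $Y$, $L_k(Y)$ is the set of its words of length $k$ and $h(Y)$ is its topological entropy. For a word $w$, $w^\infty$ is the periodic sequence (or past) it generates and $\mu_w$ is the corresponding invariant probability.

The prices are fixed. Until the end of the proof we treat $\pi=(\xi,W)$ as the parameter. By Appendix~\ref{a1}, there is a connected open set $\cP$ of systems, of full measure, on which every past $x$ has a stationary covariance $P(x)$ with $P(xa)=\rho_a(P(x))$. It attracts all solutions exponentially, and it extends holomorphically in $\xi$ to a connected complex neighborhood of $\cP$.

For pasts $x,\tilde x$ and futures $y,y'$ put
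\[
M(x,\tilde x,y,y')=\sum_{t\ge1}\big[P(xy_{[1,t]})-P(\tilde xy_{[1,t]})-P(xy'_{[1,t]})+P(\tilde xy'_{[1,t]})\big].
\]

We fix a small closed cube $\Xi$ of parameters on which $\xi\in\cP$, $\det A\neq0$ and $W>0$. We take it so small that the holomorphic extension is bounded on a complex polydisc of twice its size. Countably many such cubes cover almost all parameters. The next proposition is proved in the appendix.

\begin{proposition}\label{ric}
There are constants $\theta=e^{-\lambda}<1$, $\Lambda\ge\max(1,\lambda)$, $\gamma>0$ and $C$ with the following properties on $\Xi$.
\begin{enumerate}
\item For every word $w$,
\[
e^{-\Lambda|w|}\|P(x)-P(\tilde x)\|\le\|P(xw)-P(\tilde xw)\|\le C\theta^{|w|}\|P(x)-P(\tilde x)\|.
\]
\item $M=\cL\,[P(x)-P(\tilde x)]$, where $\cL=\cL(x,\tilde x,y,y')$ is a linear operator on symmetric matrices of norm at most $C$. Both $M$ and $\cL$ change by at most $C\theta^k$ if the four arguments are modified beyond $k$ letters.
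\item If $x_0\ne\tilde x_0$, then $\Leb\{\pi\in\Xi:\|P(x)-P(\tilde x)\|\le\eta\}\le C\eta^\gamma$. If $y_1\ne y_1'$, then $\Leb\{\pi\in\Xi:|\det\cL|\le\eta\}\le C\eta^\gamma$.
\end{enumerate}
\end{proposition}

We compare pasts with the pseudometric
\[
d(x,\tilde x)=\sup_w\theta^{-|w|}\|P(xw)-P(\tilde xw)\|.
\]
It is comparable to $\|P(x)-P(\tilde x)\|$, and $d(xa,\tilde xa)\le\theta\, d(x,\tilde x)$. Define
\[
f(x)=\tr(WP(x))+\kappa_{x_0},\qquad \beta=\inf_w\int f\,d\mu_w,\qquad \Phi_w(x)=\sum_{t=1}^{|w|}\big(f(xw_{[1,t]})-\beta\big).
\]
The prices cancel in differences, so $|\Phi_w(x)-\Phi_w(\tilde x)|\le Cd(x,\tilde x)$ uniformly in $w$. Moreover $\Phi_w(w^\infty)\ge0$. Hence the infimum over all words, including the empty one,
\[
u(x)=\inf_w\Phi_w(x),
\]
is finite and $C$-Lipschitz for $d$, and the \emph{excess}
\[
\Delta(xa)=f(xa)-\beta+u(xa)-u(x)
\]
is nonnegative. Thus $u$ is a Lipschitz subaction. This construction by an infimum over all horizons is standard; see \cite{STY} for its Lax--Oleinik form on hyperbolic sets.

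It follows that $\beta$ is the optimal cost, and that the empirical measures of an optimal schedule accumulate only on invariant measures minimizing $\int f$. To prove that $\pi$ is locked, it suffices to find a periodic measure which is the only minimizing measure for all nearby parameters.

\begin{definition}
The \emph{defect} of $w^\infty$ is $\Phi_w(w^\infty)$, that is, the total excess over a period. Let $Z_L(\pi)$ be the closure of the set of periodic sequences of defect at most $e^{-L}$. The \emph{Aubry set} is $Z(\pi)=\bigcap_LZ_L(\pi)$.
\end{definition}

The excess is at most $e^{-L}$ everywhere on $Z_L$. We shall use the following \emph{closing property}. Suppose $z$ has zero excess on $(t_1,t_2]$, with $t_2-t_1\ge k$, and its pasts at $t_1$ and $t_2$ end with the same $k$ letters. Then $w=z_{(t_1,t_2]}$ has defect at most $C\theta^k$, by the Lipschitz bounds on $\Phi_w$ and $u$.

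In particular every minimal subshift of zero excess lies in $Z$. The support of a minimizing measure contains such a subshift, so $Z\neq\emptyset$.

\begin{lemma}[Exchange inequality]\label{exch}
Let $z,z',\tilde z,\tilde z'$ have excess at most $\eta$ at times $1,\dots,s$. Assume
\[
z_{[1,s]}=\tilde z_{[1,s]},\qquad z'_{[1,s]}=\tilde z'_{[1,s]},\qquad d(z^-,z'^-)\le r,\qquad d(\tilde z^-,\tilde z'^-)\le r.
\]
Then
\[
\big|\tr\big(WM(z^-,\tilde z^-,z^+,z'^+)\big)\big|\le C\big(\theta^sd(z^-,\tilde z^-)+r+s\eta\big).
\]
\end{lemma}

\begin{proof}
Put $x=z^-$, $\tilde x=\tilde z^-$, $w=z_{[1,s]}$, $w'=z'_{[1,s]}$. We have $\Phi_w(x)=u(x)-u(xw)+O(s\eta)$, and likewise at $\tilde x$. Hence
\[
\Phi_w(x)-\Phi_w(\tilde x)=u(x)-u(\tilde x)+O\big(\theta^sd(x,\tilde x)+s\eta\big).
\]
The same holds for $w'$ at the pasts $z'^-,\tilde z'^-$, and therefore at $x,\tilde x$ with an additional error $O(r)$. Subtract the two relations. The left side becomes $\tr(WM)+O(\theta^sd(x,\tilde x))$.
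\end{proof}

We also use repeatedly that, for fixed $\xi$ and a fixed symmetric matrix $M\neq0$,
\begin{equation}\label{slab}
\Leb\{W:(\xi,W)\in\Xi,\ |\tr(WM)|\le\eta\|M\|\}\le C\eta .
\end{equation}
Finite words are made into pasts or futures by completing them with the letter $1$.

\section{The entropy of the Aubry set}\label{s3}

\begin{proposition}\label{zero}
For almost every $\pi\in\Xi$, $h(Z(\pi))=0$.
\end{proposition}

\begin{proof}
Suppose $h(Z(\pi))\ge h_0>0$ on a set of positive measure, and let $\eps>0$ be small. Every subshift lies in a subshift of finite type whose entropy is larger by at most $\eps$, and there are countably many of those. So we find a subshift of finite type $Y$, of entropy $h\ge h_0$, and a set $E$ of positive measure on which $Z(\pi)\subset Y$ and $h(Z(\pi))\ge h-\eps$.

\emph{Step 1.} Call $(v,\tilde v,w,w')\in L_k(Y)^4$ a \emph{rectangle} of $\pi$ if $vw$, $\tilde vw$, $vw'$, $\tilde vw'$ are words of $Z(\pi)$. Two applications of the Cauchy--Schwarz inequality show that, for $\pi\in E$, the number of rectangles is at least
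\[
|L_{2k}(Z(\pi))|^4/|L_k(Y)|^4\ge c_\eps e^{(4h-12\eps)k}.
\]
Let $\ell=\lceil20\eps k/h_0\rceil$. Call a quadruple \emph{deep} if $v,\tilde v$ share their last $\ell$ letters or $w,w'$ share their first $\ell$ letters. There are at most
\[
2|L_k(Y)|^3|L_{k-\ell}(Y)|\le C_\eps e^{(4h-16\eps)k}
\]
deep quadruples. For large $k$, at least half of the rectangles of $\pi$ are therefore not deep.

\emph{Step 2.} Fix a quadruple which is not deep, and let $M$ be its matrix. A common prefix of the futures can be moved to the pasts without changing $M$. Apply Proposition~\ref{ric} with $\eta=\theta^{k/8}$. Outside a set of measure $C\theta^{\gamma k/8}$ we get
\[
\|M\|\ge c\,\theta^{k/4}e^{-2\Lambda\ell}\ge\theta^{k/2},
\]
provided $\eps$ is small and $k$ is large. If the quadruple is a rectangle of $\pi$, Lemma~\ref{exch} gives $|\tr(WM)|\le C\theta^k$. By \eqref{slab}, it is a rectangle only on a set of measure at most $Ce^{-\gamma'k}$, where $\gamma'>0$ does not depend on $\eps$.

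\emph{Step 3.} Integrating over $E$ the number of rectangles which are not deep, we obtain
\[
\tfrac12\Leb(E)\,c_\eps e^{(4h-12\eps)k}\le C_\eps e^{(4h+4\eps)k}e^{-\gamma'k}.
\]
This fails for large $k$ when $16\eps<\gamma'$.
\end{proof}

\begin{lemma}\label{sep}
Let $Y$ be a subshift with $4h(Y)<\gamma\lambda$. For almost every $\pi\in\Xi$ there is $c>0$ such that, for all pasts $x,\tilde x$ and futures $y,y'$ of elements of $Y$,
\begin{align}
\|M(x,\tilde x,y,y')\|&\ge c\,d(x,\tilde x)&&\text{if }y_1\ne y_1',\label{sep1}\\
d(x,\tilde x)&\ge c\,e^{-\Lambda k}&&\text{if $x,\tilde x$ differ in their last $k$ letters}.\label{sep2}
\end{align}
\end{lemma}

\begin{proof}
Suppose $\det\cL$ vanishes at $\pi$ for some quadruple with $y_1\neq y_1'$. Then for every $k$ it is $O(\theta^k)$ for one of at most $|L_k(Y)|^4$ truncated quadruples. The measure of such $\pi$ is at most $C|L_k(Y)|^4\theta^{\gamma k}$, which tends to $0$. For the remaining $\pi$, compactness bounds $|\det\cL|$ from below, which gives \eqref{sep1}.

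In the same way $\|P(x)-P(\tilde x)\|$ is almost surely bounded below when $x_0\ne\tilde x_0$. Item 1 of Proposition~\ref{ric} then gives \eqref{sep2}.
\end{proof}

\section{The complexity of almost optimal schedules}\label{s4}

\begin{definition}
A \emph{fork} is a pair of sequences $(z,z')$ with $z_1\ne z_1'$. Its \emph{gap} is $d(z^-,z'^-)$ and its \emph{$s$-type} is $(z_{[1,s]},z'_{[1,s]})$. For $\pi\in\Xi$ and $E\subset\Xi$ we put
\[
\cV_k(\pi)=L_k(Z_{6\Lambda k}(\pi)),\qquad N_k(E)=\Big|\bigcup_{\pi\in E}\cV_k(\pi)\Big|.
\]
\end{definition}

The aim of this section is the following statement. An integer is \emph{dyadic} if it is a power of $2$.

\begin{proposition}\label{cx}
Up to a null set, $\Xi$ is a countable union of Borel sets $E$ with the following properties, for a constant $C$ depending on $E$.
\begin{enumerate}
\item For $\pi\in E$, \eqref{sep2} holds on $Z(\pi)$, and $|\cV_k(\pi)|\le k^C$ for $k\ge2$.
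\item For large dyadic $k$ and $\pi\in E$ there is a set $\cG_k(\pi)$ with
\[
\cV_k(\pi)\subset\cG_k(\pi)\subset L_k(Z_{\lambda k/4}(\pi)),\qquad|\cG_k(\pi)|\le k^C.
\]
The map $\cG_k$ takes at most $\exp(C\log^3k)$ values on $E$.
\item Let $\pi\in E$, let $\ell$ be large depending on $\pi$, and let $\log^4\ell\le s\le\ell$. If two forks $(z,z')$, $(\tilde z,\tilde z')$ in $Z(\pi)$ have gaps at most $e^{-\ell}$ and the same $s$-type, then $d(z^-,\tilde z^-)\le\theta^{-s/3}e^{-\ell}$.
\end{enumerate}
\end{proposition}

The proof alternates two lemmas. The first turns a bound on $N_k(E)$ into a bound on each $|\cV_k(\pi)|$, and the second does the reverse. Set $J=\lceil3\Lambda/\lambda\rceil$ and $C_0=16J/\lambda$.

\begin{lemma}\label{forks}
Let $Y$ be as in Lemma~\ref{sep}. Let $E$ be a Borel set such that, for some $L_0$, $Z_{L_0}(\pi)\subset Y$ for all $\pi\in E$. For almost every $\pi\in E$, all large $k$, and every integer $s$ with $C_0\log(kN_k(E))\le s\le k$, the following hold.
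\begin{enumerate}
\item Let $r\ge e^{-3\Lambda k}$. If two forks $(z,z')$, $(\tilde z,\tilde z')$ in $Z_{6\Lambda k}$ have gaps at most $r$ and the same $s$-type, then $d(z^-,\tilde z^-)\le\theta^{-s/3}r$.
\item $|\cV_k(\pi)|\le k^3|\cV_s(\pi)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part 1.} Consider the quadruples of words each of which is a concatenation of $J$ words of $\bigcup_{\pi\in E}\cV_k(\pi)$. There are at most $N_k(E)^{4J}$ of them. Put $\eta_k=k^{-2}N_k(E)^{-4J}$. By \eqref{slab} and the Borel--Cantelli lemma, for almost every $\pi$ and all large $k$, their matrices all satisfy $|\tr(WM)|\ge\eta_k\|M\|$.

The truncation of $(z^-,\tilde z^-,z^+,z'^+)$ to $Jk$ letters is one of these quadruples. Truncation changes $M$ by at most $C\theta^{Jk}\le Cr$. With $\delta=d(z^-,\tilde z^-)$, inequality \eqref{sep1} and Lemma~\ref{exch} give
\[
c\,\eta_k\,\delta\le C(\theta^s\delta+r).
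\]
The choice of $C_0$ gives $\eta_k\ge\theta^{s/4}$. Since $s\to\infty$ with $k$, item 1 follows.

\emph{Part 2.} Let $\mathcal N(r)$ be the least number of sets of diameter at most $r$ covering the pasts of $Z_{6\Lambda k}$. We claim that
\begin{equation}\label{cover}
\mathcal N(r/2)\le\mathcal N(r)+s|\cV_s|^2\qquad\text{for }r\ge e^{-2\Lambda k}.
\end{equation}
Take an optimal cover at scale $r$. We must cover the pasts $(\sigma^sz)^-$ with $z\in Z_{6\Lambda k}$. For a set $B$ of the cover, consider the words $z_{[1,s]}$ with $z^-\in B$.

If there is only one such word $w$, then $Bw$ has diameter at most $\theta^sr\le r/2$.

Otherwise let $t<s$ be the length of their longest common prefix. For each $z$ with $z^-\in B$, the sequence $\sigma^tz$ is the first member of a fork of gap at most $\theta^tr$. By item 1, the pasts of the first members of all such forks of a given $s$-type form a set of diameter at most $\theta^{t-s/3}r$. The type determines $z_{[t+1,s]}$. Appending this word produces a set of diameter at most $\theta^{2s/3}r\le r/2$. These sets depend only on $t$ and on the type, which proves \eqref{cover}.

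Applying \eqref{cover} $O(k)$ times gives $\mathcal N(e^{-2\Lambda k})\le Cks|\cV_s|^2$. By \eqref{sep2}, for large $k$ a set of diameter $e^{-2\Lambda k}$ determines the last $k$ letters. Item 2 follows.
\end{proof}

We need the following bound on sign patterns \cite{War,PR}: $N$ real polynomials of degree at most $g$ in $D$ variables realize at most $(C_DNg)^D$ sign vectors in $\{-,0,+\}^N$.

\begin{lemma}\label{count}
Let $b_k\ge k$ be nondecreasing, with $\log b_k=O(k^{1/10})$. Suppose $|\cV_k(\pi)|\le b_k$ for all $k$ and all $\pi\in E$. Then for large dyadic $k$ there are sets
\begin{equation}\label{sandwich}
\cV_k(\pi)\subset\cG_k(\pi)\subset L_k(Z_{\lambda k/4}(\pi)),\qquad|\cG_k(\pi)|\le b_k^C,
\end{equation}
taking at most $\exp(C\log k\,\log^2b_k)$ values on $E$. For all large $k$, $N_k(E)$ satisfies a bound of the same form.
\end{lemma}

\begin{proof}
The size bound follows from the second inclusion. Indeed a word of $L_k(Z_{\lambda k/4})$ is covered by a bounded number of words of $\cV_{k'}$, where $k'=\lfloor\lambda k/(24\Lambda)\rfloor$. We start with $\cG_{k_0}=\cV_{k_0}$ for a large dyadic $k_0$, and construct $\cG_{2k}$ from $\cG_k$. Put $N=|\cG_k|$.

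\emph{Step 1.} For $v,v'\in\cG_k$, let $\omega(v,v')$ be a polynomial in $\pi$ of degree $O(k)$ which approximates $\sum_{t=1}^kf(vv'_{[1,t]})$ within $\theta^k$ on $\Xi$. A Taylor polynomial will do. We regard $\omega$ as a weight on the complete directed graph with loops on $\cG_k$. Then:
\begin{itemize}
\item a closed walk of $j$ edges spells a periodic word of defect $\sum\omega-jk\beta+O(j\theta^k)$;
\item if $vv'\in\cV_{2k}$, then $\omega(v,v')=k\beta+u(v)-u(v')+O(\theta^k)$.
\end{itemize}
Let $m_j(v,v')$ be the least weight of a walk of $j$ edges from $v$ to $v'$, and put
\[
\tilde\beta=\min_{v}\min_{1\le j\le N}m_j(v,v)/j.
\]
Define $\cG_{2k}$ as the set of words $vv'$ such that, for some $1\le j\le N$,
\begin{equation}\label{rule}
\omega(v,v')+m_{j-1}(v',v)\le j\tilde\beta+\theta^{2k/3}.
\end{equation}

\emph{Step 2.} A word $vv'\in\cV_{2k}$ occurs in a periodic sequence of $Z_{12\Lambda k}$. Cutting this sequence into blocks of length $k$ gives a closed walk through the edge $(v,v')$, all of whose edges spell words of $\cV_{2k}$. Extract a simple cycle through that edge. It has $j\le N$ edges and weight $jk\beta+O(j\theta^k)$.

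Since $\cV_{2k}\ne\emptyset$ and defects are nonnegative, this shows that $\tilde\beta=k\beta+O(\theta^k)$. As $N\theta^k=o(\theta^{2k/3})$, it also shows that $\cV_{2k}\subset\cG_{2k}$. Conversely, \eqref{rule} places $vv'$ in a periodic sequence of defect at most $\theta^{2k/3}+CN\theta^k\le\theta^{k/2}$. So \eqref{sandwich} holds at $2k$.

\emph{Step 3.} Fix the value of $\cG_k$. The formula
\[
m_j(v,v')=\min_{v''}\big[m_{\lceil j/2\rceil}(v,v'')+m_{\lfloor j/2\rfloor}(v'',v')\big]
\]
computes all the $m_j$ with $j\le N$ in $\lceil\log_2N\rceil$ rounds. Two more rounds compute $\tilde\beta$ and test \eqref{rule}. Given the outcomes of the earlier rounds, each round is decided by the signs of $O(N^5)$ polynomials of degree $O(k)$. So $\cG_{2k}$ has at most $\exp(C\log^2(kN))$ possible values for each value of $\cG_k$. Multiplying over the dyadic scales gives the stated count.

Finally, if $2^j\le k<2^{j+1}$, a word of $\cV_k$ is determined by its prefix and its suffix of length $2^j$, which lie in $\cV_{2^j}$. This bounds $N_k(E)$.
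\end{proof}

\begin{proof}[Proof of Proposition~\ref{cx}]
By Proposition~\ref{zero}, almost every $Z(\pi)$ lies in a subshift of finite type $Y$ with $h(Y)<\min(\gamma\lambda/4,\,2^{-12}/C_0)$. By compactness $Z_L(\pi)\subset Y$ for large $L$. We may therefore work on a set $E$ as in Lemma~\ref{forks}. Below we discard null sets and split $E$ into countably many Borel pieces whenever a constant depending on $\pi$ has to be made uniform. Put $g(k)=\log|\cV_k(\pi)|$.

Since $N_k(E)\le|L_k(Y)|$ for large $k$, Lemma~\ref{forks} applies with $s=\lceil2^{-11}k\rceil$. It gives $g(k)\le3\log k+2g(\lceil2^{-11}k\rceil)$, hence $g(k)=O(k^{1/10})$.

Lemma~\ref{count} now gives $\log N_k(E)=O(k^{1/5}\log k)$. So Lemma~\ref{forks} applies with $s=\lceil k^{1/4}\rceil$, and $g(k)\le3\log k+2g(\lceil k^{1/4}\rceil)$. Hence $g(k)=O(\log k)$, which gives item 1.

A second use of Lemma~\ref{count} gives item 2, and $\log N_k(E)=O(\log^3k)$. Item 3 is then the first assertion of Lemma~\ref{forks} with $k=\lceil\ell\rceil$.
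\end{proof}

\section{The periods of the Rauzy graphs}\label{s5}

A set of words of length $k$ is the edge set of a graph, in which a word leads from its prefix to its suffix of length $k-1$. Closed paths correspond to periodic sequences. For a letter $b$ we introduce the formal series
\[
\chi_b(x)=\sum_{i\ge0}\mathbf 1[x_{-i}=b]\,\eps^i\in\mathbb Z[[\eps]].
\]
The coefficient of $\eps^i$ in $\chi_b^j$ is an integer-valued function of the last $i+1$ letters. We call its integral against a measure the \emph{$(b,i,j)$-moment} of that measure.

\begin{proposition}\label{rigid}
For almost every $\pi\in\Xi$ and all large dyadic $k$, the closed paths of the graph $\cV_k(\pi)$ all have the same $(b,i,j)$-moments for $i,j\le k^{1/3}$.
\end{proposition}

\begin{proof}
Work on a set $E$ given by Proposition~\ref{cx}. For each value of $\cG_k$, choose simple cycles whose indicator vectors form a basis of the span of all cycles of that graph. There are at most $k^C$ of them, each of length at most $k^C$. To two basis cycles $w,w'$ of the same graph we attach
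\[
F_{w,w'}(\pi)=\int f\,d\mu_w-\int f\,d\mu_{w'}.
\]
This gives at most $\exp(C\log^3k)$ holomorphic functions, locally uniformly bounded on the complex domain.

Up to $O(\theta^k)$, the excess depends only on the last $k$ letters. It is therefore $O(\theta^{k/4})$ along every closed path of $\cG_k(\pi)$. So $|F_{w,w'}(\pi)|\le C\theta^{k/4}$ when $w,w'$ are basis cycles of $\cG_k(\pi)$.

Let $\Omega'$ be the compact set of Lemma~\ref{mom}. If $\sup_{\Omega'}|F_{w,w'}|\ge e^{-\sqrt k}$, then by Lemma~\ref{small} the inequality $|F_{w,w'}|\le C\theta^{k/4}$ holds only on a subset of $\Xi$ of measure $Ce^{-c\sqrt k}$. By Borel--Cantelli, for almost every $\pi\in E$ and large $k$, all pairs of basis cycles of $\cG_k(\pi)$ satisfy $\sup_{\Omega'}|F_{w,w'}|<e^{-\sqrt k}$.

Consider the coefficient of $\eps^i$ in $(1-\eps)^{j+1}\int\chi_b^j\,d(\mu_w-\mu_{w'})$, for $i,j\le k^{1/3}$. By Lemma~\ref{mom} it is at most $e^{-c\sqrt k}$ in absolute value. It is also a rational number whose denominator divides $|w||w'|\le k^{2C}$. So it vanishes. As $1-\eps$ is invertible, the basis cycles have the same moments. By linearity, so do all closed paths.
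\end{proof}

For a minimal subshift $K$, the \emph{Rauzy graph} $L_k(K)$ is strongly connected. Its \emph{period} $q_k$ is the greatest common divisor of the lengths of its closed paths. Note that $q_k$ divides $q_{k+1}$.

\begin{proposition}\label{period}
For almost every $\pi$, if $K\subset Z(\pi)$ is minimal and infinite, then $q_k\ge k^{1/10}$ for all large $k$.
\end{proposition}

\begin{proof}
Let $k$ be large and dyadic, let $q=q_k$, and put $D=3q$. It suffices to show that $D^3>k^{1/3}$, so assume the contrary.

Let $\nu$ be an invariant probability on $K$; it has full support. Its marginal on $L_k(K)$ is a convex combination of those of closed paths. By Proposition~\ref{rigid}, for $i,j\le k^{1/3}$ each moment of $\nu$ equals the corresponding moment of every closed path. Its product with the length of any closed path is thus an integer. Hence these moments lie in $q^{-1}\mathbb Z$.

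Choose a letter $b$ whose indicator sequences form an infinite subshift. By the Morse--Hedlund theorem, that subshift has at least $D$ words of length $D$. Heine's identity, read coefficient by coefficient, gives
\[
\det\Big(\int\chi_b^{i+j}\,d\nu\Big)_{0\le i,j<D}
=\frac1{D!}\int\prod_{i<j}\big(\chi_b(x^i)-\chi_b(x^j)\big)^2\,d\nu^{\otimes D}.
\]
Whenever the integrand is a nonzero series, its lowest coefficient is $1$. Let $v$ be the least order attained with positive probability. Choosing $D$ pasts with distinct indicator words of length $D$ shows that $v<D^3$. The coefficient of $\eps^v$ on the right therefore lies in $(0,1/D!]$.

On the left, this coefficient lies in $q^{-D}\mathbb Z$. Hence $q^D\ge D!>(3q/e)^D$, which is absurd.
\end{proof}

\section{Periodicity of the Aubry set}\label{s6}

\begin{proposition}\label{nomin}
For almost every $\pi$, every minimal subset of $Z(\pi)$ is a periodic orbit.
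\end{proposition}

\begin{proof}
Let $\pi$ satisfy Propositions~\ref{cx} and~\ref{period}, and suppose that $K\subset Z(\pi)$ is minimal and infinite. All forks below are in $K$. Let $T(s)$ be the number of $s$-types of forks of gap at most $\exp(-s^{12})$. We obtain two incompatible bounds on $T(s)$.

\emph{Step 1. For large $k$, the period $q_k$ singles out a closest fork.} The cyclic classes of the Rauzy graph define a \emph{phase} $\varphi$ on the pasts of $K$. It takes all values in $\mathbb Z/q_k\mathbb Z$, depends on the last $k-1$ letters, and satisfies $\varphi(xa)=\varphi(x)+1$. Let $e^{-\ell_k}$ be the least distance between two pasts of different phases.

By \eqref{sep2}, $\ell_k\le2\Lambda k$. On the other hand, the phase is determined by the last $j$ letters as soon as $C\theta^j<e^{-\ell_k}$. For such $j\geq2$ we get $k^{1/10}\le q_k\le|L_j(K)|\le j^C$. So there is $c_1\in(0,1)$ with
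\begin{equation}\label{depth}
k^{c_1}\le\ell_k\le2\Lambda k .
\end{equation}

Take $z,z'\in K$ whose pasts realize the least distance. Then $z_1\ne z_1'$, since otherwise the next pasts would be closer and would still have different phases. So $(z,z')$ is a fork. We claim that if $\log^4\ell_k\le s\le\ell_k$, no fork of the same $s$-type has a smaller gap.

Suppose $(\tilde z,\tilde z')$ is such a fork. Item 3 of Proposition~\ref{cx} gives
\[
d\big((\sigma^sz)^-,(\sigma^s\tilde z)^-\big)\le\theta^{2s/3}e^{-\ell_k}<e^{-\ell_k}.
\]
Hence $z^-$ and $\tilde z^-$ have the same phase. By symmetry, so do $z'^-$ and $\tilde z'^-$. The pasts $\tilde z^-$ and $\tilde z'^-$ have the same phase because their gap is smaller than $e^{-\ell_k}$. Thus $z^-$ and $z'^-$ have the same phase, a contradiction.

\emph{Step 2. $T(s)\ge c\log s$ for large $s$.} Put $k_0=\lceil s^{12/c_1}\rceil$ and $k_{i+1}=\lceil k_i^{2/c_1}\rceil$. By \eqref{depth} the numbers $\ell_{k_i}$ are distinct, and for $i\le c\log s$ they lie in $[s^{12},\exp(s^{1/4})]$. By Step 1, each $e^{-\ell_{k_i}}$ is the least gap of some $s$-type. These types are therefore distinct.

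\emph{Step 3. For large $s$, $T(s)\le m^2T(s')^3$, where $s'=\lceil(12\log s)^4\rceil$.} Put $k=\lfloor s^{12}/(4\Lambda)\rfloor$. We apply item 3 of Proposition~\ref{cx} to $s'$-types, first with $\ell=s^{12}$ and then with $\ell=s^{12}/2$. Together with \eqref{sep2}, this gives two facts.
\begin{enumerate}
\item[(a)] There are at most $T(s')$ sets $B$ of pasts, of diameter at most $\exp(-s^{12}/2)$, such that every fork of gap at most $\exp(-s^{12})$ has both its pasts in one of them. Each $B$ determines the last $k$ letters.
\item[(b)] There is a list of at most $T(s')$ words of length $k$ such that, for every fork $(z,z')$ of gap at most $\exp(-s^{12}/2)$, the past $z^-$ ends with a word of the list.
\end{enumerate}

Fix $B$ as in (a), with last $k$ letters $w$. Consider the tree of the words $z_{[1,s]}$ with $z\in K$ and $z^-\in B$. A branching vertex $v$ yields a fork as in (b), so the suffix of length $k$ of $wv$ belongs to the list.

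Distinct vertices $v,v'$ give distinct suffixes. This is clear if $|v|=|v'|$. If $|v|<|v'|$ and the suffixes agree, then a word of length $k-s$ occurs twice in $w$ at distance $|v'|-|v|<s$. The graph $L_{k-s+1}(K)$ then has a closed path of length less than $s$. But its period is at least $(k-s)^{1/10}>s$.

So the tree has at most $T(s')$ branching vertices, and at most $mT(s')$ leaves. Counting pairs of leaves for each $B$ proves the claim.

\emph{Step 4.} Apply Step 3 three times, and then use the trivial bound $T(s)\le m^{2s}$. This gives $\log T(s)=O\big((\log\log\log s)^4\big)$, which contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1. For almost every $\pi$, $Z(\pi)$ is a single periodic orbit.} By Proposition~\ref{nomin}, $Z(\pi)$ contains a periodic orbit $O$, of least period $\tau$. Write $e_i=\mathbf 1[x_{-i}=b]$. Every invariant measure $\nu$ satisfies
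\[
(1-\eps^2)\int\chi_b^2\,d\nu=\int e_0^2\,d\nu+2\sum_{i\ge1}\eps^i\int e_0e_i\,d\nu .
\]
So the moments with $j=2$ and $i\le\tau$ determine $\int(e_0-e_\tau)^2\,d\nu$, which vanishes on $O$. By Proposition~\ref{rigid}, for large dyadic $k$ every periodic sequence in $Z_{6\Lambda k}$ has period $\tau$.

Thus $Z(\pi)$ is a finite union of optimal periodic orbits. By Lemma~\ref{mom}, two distinct periodic orbits have the same cost only on a null set. Hence $Z(\pi)=O$ almost surely.

\emph{Step 2. If $Z(\pi)=O$, then $\pi$ is locked.} Call a time $t$ \emph{bad} for $z$ if $z_{(t-2\tau,t]}$ is not a word of $O$. We claim that there are $R$ and $c_2>0$ such that the total excess within distance $R$ of any bad time is at least $c_2$.

If not, compactness gives a sequence $z\notin O$ of zero excess at all times. Its two limit sets contain minimal sets, which lie in $Z(\pi)=O$. So arbitrarily long words of $O$ occur in $z$ on both sides. The closing property gives $z\in Z(\pi)$, a contradiction.

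It follows that the defect of a periodic sequence is at least $c_3$ times the number of its bad times in a period, where $c_3=c_2/(2R+1)$.

For $\pi'$ near $\pi$, let $g$ be $f_{\pi'}-f_\pi$ minus its mean on $O$. Let $\|g\|$ be $\sup|g|$ plus the sum over $j$ of the oscillations of $g$ among pasts sharing their last $j$ letters. These oscillations are at most $\min(2\sup|g|,C\theta^j)$, with $C$ and $\theta<1$ locally uniform. Hence $\|g\|\to0$ as $\pi'\to\pi$.

During a maximal run of good times a sequence follows a single element of $O$, so the sum of $g$ over the run is at most $(\tau+1)\|g\|$ in absolute value. The sum of $g$ over a period is therefore at most $(\tau+2)\|g\|$ times the number of bad times. For $\pi'$ close to $\pi$ and every periodic measure $\nu$, we obtain
\[
\int f_{\pi'}\,d\nu-\int f_{\pi'}\,d\mu_O\ \ge\ \tfrac12c_3\,\nu(\text{time $0$ is bad}),
\]
where $\mu_O$ is the invariant measure on $O$. Periodic measures are dense, so this holds for every invariant $\nu$. Thus $\mu_O$ is the only minimizing measure at $\pi'$.

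\emph{Step 3.} The locked pairs $(\xi,W)$ form an open set, and we have shown that it has full measure. A linear change of state coordinates by $U$ maps
\[
(A,Q,H_a,W)\longmapsto(UAU^{-1},\,UQU^T,\,H_aU^{-1},\,U^{-T}WU^{-1})
\]
and preserves all costs. These changes act transitively on the weights, so the slices of the locked set at any two weights are linearly isomorphic. By Fubini's theorem, every slice has full measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Up to a constant, the prediction cost is the cost \eqref{cost} with weight $A^TWA$. The map $(\xi,W)\mapsto(\xi,A^TWA)$ is a diffeomorphism where $\det A\ne0$. So the locked pairs again have full measure, and Step 3 applies unchanged. Near a locked system of $\cP$, the optimal cost is that of a fixed periodic schedule, which is analytic.
\end{proof}

\appendix
\section{The switched Riccati recursion}\label{app}

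\subsection{The stationary covariance}\label{a1}

For a word $w$ of length $N$, let $O_w$ be the matrix with block rows $H_{w_t}A^t$, $1\le t\le N$. Let $\cP$ be the set of systems for which, for some $N$ and every word $w$ of length $N$,
\[
|A^Nv|<|v|\qquad\text{for all nonzero }v\in\ker O_w.
\]
Equivalently, $\|A^N-\Gamma_wO_w\|<1$ for some matrices $\Gamma_w$. So $\cP$ is open. It is connected, because it is stable under $A\mapsto tA$ for $t\in[0,1]$ and contains the convex set $\{A=0\}$. It has full measure, because for $N=n$ each $O_w$ is generically injective. To see this, take $A$ diagonal with distinct nonzero entries and $(1,\dots,1)$ as the first row of every $H_a$.

The Kalman filter is at least as good as the linear estimator of gain $\Gamma_w$. The covariance $N$ steps after $P$ is thus at most
\[
(A^N-\Gamma_wO_w)P(A^N-\Gamma_wO_w)^T+CI.
\]
So the covariances are bounded, uniformly in the schedule and locally uniformly in $\xi\in\cP$. After one step they are also bounded below by a positive multiple of $I$.

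Put $R=APA^T+Q$ and
\[
F_a(P)=(I+RH_a^TH_a)^{-1}A=\rho_a(P)R^{-1}A.
\]
A direct computation gives
\begin{equation}\label{diff}
\rho_a(P)-\rho_a(\tilde P)=F_a(P)\,(P-\tilde P)\,F_a(\tilde P)^T.
\end{equation}
On bounded sets $APA^T\le\theta^2R$ for some $\theta<1$. As $R^{-1}\le\rho_a(P)^{-1}$, we get
\[
F_a(P)PF_a(P)^T\le\theta^2\rho_a(P).
\]
A product of $t$ consecutive matrices $F_a$ along a solution therefore has norm at most $C\theta^t$.

By \eqref{diff}, any two solutions for the same schedule converge to each other exponentially. This defines $P(x)$. It also proves item 1 of Proposition~\ref{ric}, the lower bound coming from the boundedness of $F_a^{-1}$ when $A$ is invertible.

Let $F_t(x,y)$ be the product of the matrices $F_a$ along $y_1\cdots y_t$, starting from $P(x)$. Item 2 holds with $\cL\delta$ equal to the symmetric part of
\begin{equation}\label{defL}
\sum_{t\ge1}\Big[F_t(x,y)\,\delta\,F_t(\tilde x,y)^T-F_t(x,y')\,\delta\,F_t(\tilde x,y')^T\Big].
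\end{equation}

Finally, view $P(xa)=\rho_a(P(x))$ as an equation for a continuous map from pasts to complex symmetric matrices. Its linearization is the identity minus an operator of spectral radius less than $1$. By the implicit function theorem, $P(\cdot)$ extends holomorphically to a complex ball around each point of $\cP$. On smaller balls the exponential decay of $F_t$ persists, so $\cL$ extends too. Two such balls can only meet in a convex set containing real points, so the extensions agree. We denote by $\Omega$ the product of the union of these balls with the space of complex symmetric matrices $W$.

\subsection{Small values of holomorphic functions}

Let $U\subset\mathbb C^D$ be open and connected, $U'\subset U$ compact, and $B\subset U$ a real ball or cube. The classical two-constants inequality says that there is $\gamma_0>0$ with
\begin{equation}\label{two}
\sup_{U'}|F|\le\big(\sup_B|F|\big)^{\gamma_0}
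\end{equation}
for every holomorphic $F$ on $U$ with $|F|\le1$. The next lemma is also classical; see \cite{Bru} for a sharper form.

\begin{lemma}\label{small}
There are $c,C>0$ such that, if $|F|\le1$ on $U$ and $\sup_{U'}|F|\ge e^{-t}$ with $t\ge1$, then
\[
\Leb\{\pi\in B:|F(\pi)|\le e^{-St}\}\le Ce^{-cS}\qquad\text{for all }S\ge0.
\]
\end{lemma}

\begin{proof}
Cover $B$ by finitely many small real balls. By \eqref{two}, each contains a point where $|F|\ge e^{-Ct}$. On every real line through that point, Cartan's estimate \cite[Lecture 11]{Lev} bounds the length of the sublevel set inside the ball by $Ce^{-cS}$. Integrate in polar coordinates.
\end{proof}

We apply the lemma on relatively compact connected open subsets of $\Omega$, after dividing by a uniform bound.

\subsection{Nondegeneracy}

We prove item 3 of Proposition~\ref{ric}. The two functions concerned are $\det\cL$ and the sum of the squares of the entries of $P(x)-P(\tilde x)$. They are holomorphic, and they depend continuously on words ranging over a compact set. By Lemma~\ref{small} and compactness, it suffices to show that none of them vanishes identically.

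At $A=0$ we have $P(x)=(Q^{-1}+H_{x_0}^TH_{x_0})^{-1}$. This settles the second function. The first is covered by the following lemma.

\begin{lemma}
If $y_1\ne y_1'$, then $\cL(x,\tilde x,y,y')$ is invertible for some system in $\cP$.
\end{lemma}

\begin{proof}
Take
\[
Av=(v_2,\dots,v_n,\,v_1+\dots+v_n),\qquad Q=\operatorname{diag}(\zeta,\dots,\zeta,1/\zeta).
\]
Let the only nonzero entry of $H_a$ be $r(a)^{-1/2}$, in position $(1,n)$, where the numbers $r(a)>0$ are distinct. This system belongs to $\cP$, with $N=n$. We let $\zeta\to0$.

\emph{Step 1.} Label the coordinates at time $t$ by $j=t-n+1,\dots,t$. Let $r_j$ be the value of $r$ at the letter used at time $j$. The covariances are bounded uniformly in $\zeta$, since an update gives $\rho_a(P)_{nn}\le r(a)$ and $\rho_a(P)_{ii}\le P_{i+1,i+1}+\zeta$ for $i<n$. The formula
\[
\rho_a(P)=R-\frac{R_{\cdot n}R_{n\cdot}}{R_{nn}+r(a)}
\]
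then shows that the covariance at time $t$ is $\operatorname{diag}(r_{t-n+1},\dots,r_t)+O(\zeta)$.

Consequently the matrix $F_a$ at time $t$ acts as follows. It drops the oldest coordinate and appends a zero. It then adds to each coordinate $j$ the sum of the $n$ previous coordinates multiplied by $\epsilon_{tj}\zeta r_j+O(\zeta^2)$. Here $\epsilon_{tj}$ equals $1$, $-1$ or $0$ according as $t=j$, $t>j$ or $t<j$.

Let $e_i$, $-n<i\le0$, be the coordinate forms at time $0$, and put $e_i=0$ for $i\ge1$. Put $s_\tau=\sum_{i\ge\tau-n}e_i$. Then $s_1,\dots,s_n$ is a basis and $s_\tau=0$ for $\tau>n$. By induction, row $j$ of $F_t$ is the linear form
\begin{equation}\label{rows}
e_j+\sum_{\tau=1}^t\big(\epsilon_{\tau j}\zeta r_j+O(\zeta^2)\big)s_\tau .
\end{equation}
Any $n$ consecutive factors have product $O(\zeta)$. So the terms $t\ge2n$ of \eqref{defL} contribute $O(\zeta^4)$.

\emph{Step 2.} Suppose that $\cL\delta_\zeta=0$ with $\|\delta_\zeta\|=1$ along a sequence $\zeta\to0$, and that $\delta_\zeta\to\delta$. We view $\delta$ as a symmetric bilinear form on linear forms. For $j\ge1$ write $r_j$ and $r_j'$ for the values along $y$ and $y'$. Then $r_1\ne r_1'$.

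Consider the entry $(n-h-g,\,n-h)$ of $\cL\delta_\zeta$, where $h\ge0$, $g\ge1$ and $h+g\le n-1$. Dividing by $\zeta$ and using \eqref{rows}, we get in the limit
\[
\sum_{j\ge1}(r_j-r_j')\sum_{\tau=j}^{j+h}\epsilon_{\tau j}\,\delta(e_{j-g},s_\tau)=0 .
\]
Taking differences in $h$ gives $\sum_{j\ge1}(r_j-r_j')\,\delta(e_{j-g},s_{j+h})=0$. By induction on $g$,
\begin{equation}\label{orth}
\delta(e_i,s_\tau)=0\qquad\text{for }1\le\tau\le i+n-1 .
\end{equation}
In particular $s_1,\dots,s_n$ are pairwise $\delta$-orthogonal.

\emph{Step 3.} Consider now the diagonal entry $(n-h,n-h)$. A row $j\le0$ of $F_t$ contributes to it
\[
O(\zeta^2)\max_{\tau\le t}|\delta_\zeta(e_j,s_\tau)|+O(\zeta^3),
\]
because the terms which do not involve the future letters cancel in \eqref{defL}. As $t\le j+n-1$, this is $o(\zeta^2)$ by \eqref{orth}. Dividing by $\zeta^2$, the rows $j\ge1$ give in the limit
\[
\sum_{j\ge1}(r_j^2-r_j'^2)\sum_{\tau=j}^{j+h}\delta(s_\tau,s_\tau)=0,\qquad0\le h\le n-1 .
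\]
Taking differences in $h$, we find successively that $\delta(s_\tau,s_\tau)=0$ for $\tau=n,n-1,\dots,1$. So $\delta=0$, a contradiction.
\end{proof}

\subsection{Recovering moments from costs}

Recall that $F_{w,w'}=\int f\,d(\mu_w-\mu_{w'})$.

\begin{lemma}\label{mom}
There are a compact set $\Omega'\subset\Omega$ and constants $C,\gamma_1>0$ such that, for all words $w,w'$, letters $b$ and integers $i,j\ge0$, the coefficient of $\eps^i$ in
\[
(1-\eps)^{j+1}\int\chi_b^j\,d(\mu_w-\mu_{w'})
\]
has absolute value at most $C\,20^{i+j}\big(\sup_{\Omega'}|F_{w,w'}|\big)^{\gamma_1}$. Moreover $F_{w,w'}\not\equiv0$ if $\mu_w\ne\mu_{w'}$.
\end{lemma}

\begin{proof}
Fix digits $d_a\in[0,1]$. For $\eps,\eta,\tau>0$ take
\[
A=\operatorname{diag}(\eps^{-1/2},0,\dots,0),\qquad Q=\operatorname{diag}(\tau\eta/\eps,1,\dots,1).
\]
Let the only nonzero entry of $H_a$ be $(\eta^{-1}+d_a)^{1/2}$, in position $(1,1)$. This system belongs to $\cP$, with $N=1$. The quantity $\omega(x)=\eta/P(x)_{11}$ satisfies
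\[
\omega(xa)=1+\eta d_a+\frac{\eps\,\omega(x)}{1+\tau\omega(x)} .
\]
For complex $\eps,\eta,\tau$ of modulus less than $1/10$, this recursion contracts the disc $|\omega-1|\le1/2$ into itself. So
\[
G(\eps,\eta,\tau)=\int\omega^{-1}\,d(\mu_w-\mu_{w'})
\]
is holomorphic on that polydisc and bounded by $4$.

For positive arguments, $\eta G$ is the difference between the values of $F_{w,w'}$ at $W=\operatorname{diag}(2,1,\dots,1)$ and at $W=I$. Let $\Omega'$ consist of these parameters, for $(\eps,\eta,\tau)\in[1/40,1/20]^3$ and all digits in $[0,1]$. By \eqref{two},
\[
|G|\le C\big(\sup_{\Omega'}|F_{w,w'}|\big)^{\gamma_1}
\]
on the closed polydisc of radius $1/20$.

At $\tau=0$ we have $\omega=(1-\eps)^{-1}+\eta\chi$, where $\chi(x)=\sum_{i\ge0}d_{x_{-i}}\eps^i$. Hence
\[
G(\eps,\eta,0)=\sum_{j\ge0}(-\eta)^j(1-\eps)^{j+1}\int\chi^j\,d(\mu_w-\mu_{w'}).
\]
Cauchy's estimates with $d_a=\mathbf 1[a=b]$ give the first assertion.

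For the second, take distinct digits and a small $\eps>0$, so that $\chi$ is injective on pasts. If $F_{w,w'}\equiv0$, the laws of $\chi$ under $\mu_w$ and $\mu_{w'}$ have the same moments. So they coincide, and $\mu_w=\mu_{w'}$.
\end{proof}

\end{document}
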